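# Four-point crossing suffices: energy bounds, strong locality and sewing for all unitary full vertex operator algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every unitary full vertex operator algebra satisfies scale-invariant energy bounds, with no rationality, cofiniteness or growth hypothesis. There are two consequences. First, every simple unitary vertex operator algebra is strongly local, as conjectured by Carpi, Kawahigashi, Longo and Weiner. With work of Henriques and Tener, this completes the correspondence between unitary vertex operator algebras and conformal nets. Second, in a compact unitary two-dimensional conformal field theory, four-point crossing symmetry implies the convergence and compatibility of all iterated operator product expansions, the trace-class condition, and genus-zero sewing by bounded operators.

## 1. Introduction

A full vertex operator algebra (full VOA) [M1] is a compact two-dimensional conformal field theory in the sense of the conformal bootstrap. Its operator product expansion (OPE) is required to converge and to be crossing symmetric only in four-point functions. Ordinary VOAs are the holomorphic case. The basic question is whether such data define a quantum field theory.

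### Previous results

**Full theories.** Huang and Kong [HK] constructed all correlation functions in the rational case. Moriwaki [M2] proved convergence and compatibility of all iterated OPEs assuming local $C_1$-cofiniteness, which supplies differential equations. That hypothesis excludes theories with $c>1$ that have nontrivial primaries and only Virasoro chiral symmetry. Adamo, Moriwaki and Tanimoto [AMT] obtained the Osterwalder–Schrader axioms for unitary full VOAs, assuming local $C_1$-cofiniteness, polynomial energy bounds and polynomial spectral density.

**Chiral theories.** Carpi, Kawahigashi, Longo and Weiner conjectured that every simple unitary VOA is *strongly local* [CKLW, Conjecture 8.18]. This means that it satisfies polynomial energy bounds and that its smeared fields generate a local net of von Neumann algebras. The conjecture was proved for many examples [CKLW, CTW], and a recent preprint treats the strongly rational case [OA].

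Henriques and Tener proved that conformal nets correspond bijectively to strongly local VOAs [HT2, HT4], and that conformal nets satisfy genus-zero sewing and the trace-class condition [HT3]. In [HT4] they give many conditions equivalent to strong locality and leave the conjecture open.

### New results

Let $F$ be a unitary full VOA in the sense of [AMT], with Hilbert completion $\mathcal H$, and put $D=L_0+\bar L_0$. Eigenvalues of $D$ are called *dimensions*. A unitary VOA is the case $\bar L_n=0$.

**Theorem A (energy bounds).** *There are $C,\eta>0$ such that*
$$\big\|e^{-tD}\,Y\big((\eta t)^Da,1\big)\,e^{-tD}\big\|\le C\|a\|\qquad(a\in F,\ 0<t\le1).$$

The power of $t$ is optimal: a quasi-primary $a$ of dimension $\Delta$ has $\|e^{-tD}Y(a,1)\mathbf 1\|=(2\sinh t)^{-\Delta}\|a\|$.

**Theorem B (the CKLW conjecture).** *Every simple unitary VOA is energy-bounded and strongly local.*

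With [HT2, HT3, HT4], it follows that simple unitary VOAs and irreducible conformal nets are in bijection, up to isomorphism.

Let $\mathbb D$ be the open unit disc. A *disc* will mean a univalent map $f$ defined near $\overline{\mathbb D}$ with $f(\overline{\mathbb D})\subset\mathbb D$. Discs are *disjoint* if these closed images are. Let $U(f)$ be the usual change-of-coordinate operator (§6.1).

**Theorem C (correlation functions and sewing).** *For every unitary full VOA:*

1. *$\operatorname{Tr}q^D<\infty$ for $0<q<1$.*
2. *There are single-valued, permutation-symmetric, real analytic functions $\Phi(a_1,z_1;\dots;a_n,z_n)$ of distinct points $z_i\in\mathbb C$, with values in the algebraic completion of $F$. For every binary tree $\mathsf T$, the iterated OPE of shape $\mathsf T$ converges to $\Phi$ absolutely and locally uniformly on the domain $U^c_{\mathsf T}$ of [M2].*
3. *For $n\ge2$, $a_i$ of dimension $\Delta_i$, and $d=\min_{i\ne j}|z_i-z_j|$,*
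$$|\langle\mathbf 1,\Phi(a_1,z_1;\dots;a_n,z_n)\rangle|\le\prod_iC\,(Cn^2/d)^{\Delta_i}\|a_i\|.$$
4. *For disjoint discs $f_1,\dots,f_n$, the map*
$$Z(f_1,\dots,f_n):a_1\otimes\dots\otimes a_n\mapsto\Phi\big(U(f_1)a_1,f_1(0);\dots;U(f_n)a_n,f_n(0)\big)$$
*extends to a trace-class operator $\mathcal H^{\otimes n}\to\mathcal H$. These operators respect operadic composition of discs.*

Theorem C concerns the bulk theory in genus zero, with $\bar z$ the complex conjugate of $z$. We do not treat non-unitary theories, boundaries or independent $\bar z$, which [M2] covers under its cofiniteness hypothesis.

### Method and credit

Crossing bounds the squared norm of a vertex operator by matrix elements of other vertex operators. By itself this is circular, because bringing a field of dimension $\Delta$ within distance $s$ of its mirror image costs $s^{-2\Delta}$. Virasoro symmetry and the quantum energy inequality reduce the power to $s^{-\kappa}$, with $\kappa$ independent of $\Delta$. Only finitely many exchanged fields then matter, and the inequality closes (§3). A second use of the same tools makes the bound scale invariant (§4).

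Splitting a crossing equation into light and heavy parts to get a self-improving bound is inspired by Adve's work on the hyperbolic bootstrap [Ad]. Lemma 2 was suggested by positivity in the pillow geometry of [MSZ]. Section 5 adapts the local energy bound method of [CTW].

## 2. Preliminaries

Constants $C$ may depend on $F$ and change from line to line. Inner products are antilinear on the left, and tensor products carry the Hilbert norm.

### 2.1 The axioms used

See [AMT, §2.2]. We have an orthogonal decomposition $F=\bigoplus F_{h,\bar h}$, with $h,\bar h\ge0$ and $h-\bar h\in\mathbb Z$. There are two commuting unitary Virasoro representations $L_n,\bar L_n$, and $L_0,\bar L_0$ give the grading. The unit vector $\mathbf 1$ is killed by $L_n,\bar L_n$ for $n\ge-1$. An antiunitary involution $\theta$ commutes with all $L_n,\bar L_n$.

The span $F_E$ of the vectors of dimension at most $E$ is finite-dimensional. Let $P_E$ be the projection onto it. Put
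$$J=L_1+\bar L_1,\qquad\Gamma=(-1)^{L_0-\bar L_0},\qquad\tau_z=e^{zL_{-1}+\bar z\bar L_{-1}},\qquad\overline F=\prod F_{h,\bar h}.$$
For $R>0$, let $\mathcal H_R\subset\overline F$ be the Hilbert space with norm $\|R^{-D}\Psi\|$.

For $z\neq0$ we have vertex operators $Y(a,z):F\to\overline F$. Write $A(a)=Y(a,1)$.

- **(V1)** $Y(\mathbf 1,z)=1$ and $Y(a,z)b=\tau_zY(b,-z)a$.
- **(V2)** $Y(L_{-1}a,z)=\partial_zY(a,z)$ and $[L_n,Y(a,z)]=\sum_{k\ge-1}\binom{n+1}{k+1}z^{n-k}Y(L_ka,z)$, and likewise for $\bar L_n$. In particular $\lambda^DY(a,z)=Y(\lambda^Da,\lambda z)\lambda^D$ for $\lambda>0$, and similarly for rotations.
- **(V3)** $\langle A(a)u,v\rangle=\langle u,A(e^J\Gamma\theta a)v\rangle$.
- **(V4)** The series $\langle u,Y(a,z)Y(b,w)v\rangle$, $\langle u,Y(b,w)Y(a,z)v\rangle$ and $\langle u,Y(Y(a,z-w)b,w)v\rangle$ converge absolutely for $|z|>|w|$, $|w|>|z|$ and $|w|>|z-w|$ respectively. They are restrictions of one real analytic function on $\{z,w\neq0,\ z\ne w\}$.

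For $X(z)=\sum_{n\ge-1}X_nz^{n+1}$ put
$$T(X)=\sum_n\big(X_nL_n+\overline{X_n}\,\bar L_n\big).$$
If $X(0)=0$, then $T(X)$ preserves $F_E$. The linear energy bound $\|L_nv\|\le C(1+|n|)^{3/2}\|(1+D)v\|$ of [GW] gives, for such $X$,
$$\|T(X)P_E\|\le C(E+1)\sup_{|z|\le2}|X(z)|,\qquad\|e^{\pm J}P_E\|\le C^{E+1}.\tag{1}$$

### 2.2 Crossing

The letter $O$ runs over a homogeneous orthonormal basis of $F$ containing $\mathbf 1$, ordered by the dimension $\Delta_O$. Put $A^-(O)=Y(O,-1)=\pm\Gamma A(O)\Gamma$.

**Lemma 1.** *Let $a,b,u,v\in F$, $0<\delta<1$ and $r=(1+\delta)^{-1/2}$. Then*
$$\langle A^-(O)a,b\rangle=\langle O,A(e^J\Gamma\theta a)e^{-J}b\rangle,\tag{2}$$
$$\langle r^DA(\delta^Da)u,\ r^DA(\delta^Db)v\rangle=\sum_O\delta^{\Delta_O}\,\langle A^-(O)r^{-2D}e^Ja,\ e^Jb\rangle\,\langle r^{2D}u,A(O)v\rangle.\tag{3}$$
*In particular $A(a)v\in\mathcal H_R$ for every $R>1$.*

*Proof.* By (V3) and (V1), the right side of (2) is $\langle\tau_1A^-(O)a,e^{-J}b\rangle$. Since $\tau_1^*=e^J$, this proves (2).

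Put $a'=r^{-2D}e^{\delta J}\Gamma\theta a$. From $e^J\lambda^D=\lambda^De^{\lambda J}$ and $\Gamma J=-J\Gamma$ we get
$$e^J\Gamma\theta\,\delta^Da=r^{2D}\delta^Da',\qquad a'=e^J\Gamma\theta\,(r^{-2D}e^Ja).$$
By (V3) and scaling, the left side of (3) is
$$\langle r^{2D}u,\ Y(\delta^Da',1+\delta)\,Y(\delta^Db,1)v\rangle.$$
By (V4) this converges and equals $\langle r^{2D}u,A(\delta^DA(a')b)v\rangle$. Expand $A(a')b$ in the basis and use (2). ∎

### 2.3 The energy inequality and the Ward identity

For smooth $p\ge0$ on the circle, let $Q(p)=\int_{p>0}p'^2/p\,d\vartheta$. Since $p'^2\le2\|p''\|_\infty\,p$, we have $Q(p)\le4\pi\|p''\|_\infty$.

The quantum energy inequality of Fewster and Hollands [FH, Theorem 4.1] gives
$$\sum_n\hat p_nL_n\ge-\frac c{48\pi}Q(p)$$
in every unitary positive-energy representation of central charge $c$. Indeed, for $p>0$ the Schwarzian transformation law makes the left side unitarily equivalent to $\beta L_0+\frac c{24}(\hat p_0-\beta)-\frac c{48\pi}Q(p)$, where $\beta\le\hat p_0$ is the harmonic mean of $p$.

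Let $X$ be holomorphic on $\mathbb D$ and smooth on $\overline{\mathbb D}$, and put $p=\operatorname{Re}(X(z)/z)$ on the circle. For a unit vector $u\in\operatorname{Dom}D$ write $\langle B\rangle_u=\operatorname{Re}\langle u,Bu\rangle$. Applying the inequality to both Virasoro algebras, we get, for a constant $\alpha$,
$$\begin{aligned}p\le\alpha&\ \Longrightarrow\ \langle T(X)\rangle_u\le\alpha\langle D\rangle_u+C\,Q(\alpha-p),\\ p\ge\alpha&\ \Longrightarrow\ \langle T(X)\rangle_u\ge\alpha\langle D\rangle_u-C\,Q(p-\alpha).\end{aligned}\tag{4}$$

For $s,t,\rho>0$ define $m_{s,t,\rho}:F\otimes F\to\mathcal H$ by
$$m_{s,t,\rho}(a\otimes v)=e^{-sD}A(\rho^Da)e^{-tD}v.$$
Let $g$ be holomorphic near $\{|z|\le e^s\}$, with $g(1)=0$. Then
$$T(X_{\rm out})\,m_{s,t,\rho}=m_{s,t,\rho}\big(T(X_{\rm pt})\otimes1+1\otimes T(X_{\rm in})\big),\tag{5}$$
where
$$X_{\rm out}(z)=zg(e^sz),\qquad X_{\rm pt}(z)=\rho^{-1}(1+\rho z)\,g(1+\rho z),\qquad X_{\rm in}(z)=zg(e^{-t}z).$$
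For polynomial $g$ this is (V2) for the vector field $zg(z)\partial_z$. The general case follows by Taylor approximation, using the linear energy bound and Lemma 1. Both $T(X_{\rm pt})$ and $T(X_{\rm in})$ preserve $F_E$.

In §§3–4 we always write $r=e^{-s}$ and $\delta=e^{2s}-1$, in agreement with Lemma 1. For $s\le1/4$ we have $2s\le\delta\le3s$.

## 3. OPE coefficients grow at most exponentially

Let $K_E$ be the norm of the map
$$F_E\otimes F_E\to\mathcal H,\qquad a\otimes v\mapsto2^{-D}A(a)v.$$
Then $1\le K_E<\infty$. Write $x\preceq y$ if $x\le C^{E+1}y$ with $C$ independent of $E$ and $s$.

**Lemma 2.** *Let $M_s$ be the restriction of $m_{s,1,s}$ to $F_E\otimes F_E$. There is $\kappa\ge1$, independent of $E$, such that*
$$K_E^2\preceq s^{-\kappa}\|M_s\|^2\qquad(0<s\le s_*:=1/36).$$

*Proof.* Put $\varepsilon=\sqrt s$. We apply (5) with
$$g(z)=G(r)-G(rz),\qquad G(z)=\Big(\frac1\varepsilon+\frac1{1-z}\Big)^{-1}=\frac{\varepsilon(1-z)}{\varepsilon+1-z}.$$
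On $\overline{\mathbb D}$ we have $\operatorname{Re}(1/G)\ge1/\varepsilon$, so $|G|\le\varepsilon$ and $\operatorname{Re}G\ge0$. Also $0<G(r)\le s$.

*The output.* Put $b=\varepsilon^{-1}+\frac12$ and $y=\cot(\vartheta/2)/(2b)$. Then
$$\operatorname{Re}G(e^{i\vartheta})=\frac1{b(1+y^2)},\qquad\Big|\frac{dy}{d\vartheta}\Big|\le b(1+y^2).$$
Hence $Q(\operatorname{Re}G)\le4\int_{\mathbb R}y^2(1+y^2)^{-2}dy=2\pi$. Since $X_{\rm out}/z=G(r)-G(z)$, (4) gives
$$\langle T(X_{\rm out})-sD\rangle_u\le C$$
for all unit $u\in\operatorname{Dom}D$, uniformly in $s$.

*The inputs.* For $|z|\le2$ we have $|X_{\rm in}(z)|\le4\varepsilon$. For $|1-w|\le3s$ we have
$$G'(w)=-\varepsilon^2(\varepsilon+1-w)^{-2}=-1+O(\varepsilon).$$
Therefore $X_{\rm pt}(z)=z+O(\varepsilon)$ on $|z|\le2$. As $T(z)=D$, (1) and (5) give
$$M_s(D\otimes1)=T(X_{\rm out})M_s+M_sB_s,\qquad\|B_s\|\le C\sqrt s\,(E+1),$$
for an operator $B_s$ on $F_E\otimes F_E$.

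*Integration.* We have $s\,\partial_sM_s=-sDM_s+M_s(D\otimes1)$. So there is a constant $\kappa\ge1$ such that, for every unit vector $\xi$,
$$s\,\partial_s\|M_s\xi\|^2\le\big(\kappa+C\sqrt s\,(E+1)\big)\|M_s\|^2.$$
Integrate, take the supremum over $\xi$, and apply Gronwall's inequality. Because $\int_0^{s_*}s^{-1/2}ds<\infty$, we get $\|M_{s_*}\|^2\preceq s^{-\kappa}\|M_s\|^2$. Finally, $K_E\le(e/s_*)^E\|M_{s_*}\|$. ∎

**Proposition 3.** *We have $K_E\le C^{E+1}$ and $\dim F_E\le C^{E+1}$. For unit vectors $u,v\in F_E$,*
$$\sum_O4^{-\Delta_O}|\langle u,A(O)v\rangle|^2\le C^{E+1}.\tag{6}$$

*Proof.* Put $d_E=\dim F_E$ and $\alpha_O=\|P_EA(O)P_E\|=\|P_EA^-(O)P_E\|$.

*Step 1: crude bounds.* By (2), (1) and Parseval's identity, unit vectors $u,v\in F_E$ satisfy
$$\sum_O4^{-\Delta_O}|\langle u,A(O)v\rangle|^2\preceq K_E^2,\tag{7}$$
and the same holds for $A^-$.

Take $O=\mathbf 1$ in (2), and sum over $a=b=e_i$ in an orthonormal basis of $F_E$. Since $\sum\theta e_i\otimes e_i$ has norm $\sqrt{d_E}$, we get $d_E\preceq K_E\sqrt{d_E}$. Thus $d_E\preceq K_E^2$. Bounding operator norms by Hilbert–Schmidt norms in (7), we obtain
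$$\sum_O4^{-\Delta_O}\alpha_O^2\preceq d_E^2K_E^2\preceq K_E^6.\tag{8}$$

*Step 2: a better bound for each fixed field.* Fix $a\in F$. Use (3) with $\delta=1/4$, $b=a$, and $u=v$ a unit vector of $F_E$. Apply Cauchy–Schwarz to the sum over $O$. By (7), the first factor is a finite constant depending only on $a$, and the second is $\preceq K_E$. Since $\|P_E\Psi\|\le r^{-E}\|r^D\Psi\|$, it follows that
$$\alpha_O^2\le C_O\,C^{E+1}K_E,\tag{9}$$
with $C_O$ independent of $E$.

*Step 3: closing the inequality.* Let $s\le s_*$. Since $s\le\delta$, the norm of $M_s$ is at most that of $a\otimes v\mapsto r^DA(\delta^Da)v$ on $F_E\otimes F_E$. By (3), the Gram operator of this last map is a sum over $O$ of tensor products of two operators. By (1), the term for $O$ has norm $\preceq\delta^{\Delta_O}\alpha_O^2$.

Split the sum at $\Delta_O=10\kappa$. Use (9) for the finitely many lighter terms and (8) for the others. With Lemma 2 this gives
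$$K_E^2\preceq s^{-\kappa}\sum_O\delta^{\Delta_O}\alpha_O^2\preceq s^{-\kappa}\big(K_E+(12s)^{10\kappa}K_E^6\big).$$
Choose $s=s_*K_E^{-1/(2\kappa)}$. Then $(12s)^{10\kappa}\le K_E^{-5}$, so $K_E^2\preceq K_E^{3/2}$. Hence $K_E\preceq1$. The other assertions follow from Step 1. ∎

## 4. Proof of Theorem A

Define
$$N(s,t,\rho)=\sup\big\{\|m_{s,t,\rho}(a\otimes v)\|:a,v\in F,\ \|a\|=\|v\|=1\big\}\in[1,\infty].$$
This is nonincreasing in $s$ and $t$, and nondecreasing in $\rho$.

By (6), $|\langle u,A(2^{-D}a)v\rangle|\le C^{E+1}\|a\|$ for unit $u,v\in F_E$. Decompose general $u,v$ into their components with dimensions in $[k,k+1)$ and sum a geometric series. This gives a number $t_*\ge1$ with
$$N(t_*,t_*,1/2)<\infty.\tag{10}$$

**Lemma 4 (doubling).** *There is $\varepsilon_1>0$ such that*
$$N(s,t,\varepsilon_1s)^2\le C\,N(t,t,6s)\qquad(0<s\le1/4,\ t>0).$$

*Proof.* Let $a,v$ be unit vectors and put $\mu=\varepsilon_1s/\delta\le\varepsilon_1$. By (3),
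$$\|m_{s,t,\varepsilon_1s}(a\otimes v)\|^2=\sum_O\delta^{\Delta_O}\beta_O\,\langle e^{-(t+2s)D}v,A(O)e^{-tD}v\rangle,$$
where $\beta_O=\langle A^-(O)r^{-2D}e^J\mu^Da,\ e^J\mu^Da\rangle$.

Decompose $a$ into components with dimensions in $[k,k+1)$. By (1) and (6),
$$\Big(\sum_O4^{-\Delta_O}|\beta_O|^2\Big)^{1/2}\le\sum_{k,l\ge0}C^{k+l+1}\varepsilon_1^{k+l},$$
which is finite for small $\varepsilon_1$. Each partial sum of the first series therefore has the form
$$\langle e^{-(t+2s)D}v,\ A((2\delta)^Dw)e^{-tD}v\rangle,\qquad w\in F,\ \|w\|\le C.$$
Since $2\delta\le6s$, the lemma follows. ∎

The next lemma increases $t$ and decreases $\rho$, at the price of decreasing $s$.

**Lemma 5 (transport).** *There is $\varepsilon_2>0$ with the following property. Let $s_0\le(1-e^{-t_0})/30$, and for $0\le x\le\ell$ put*
$$s(x)=s_0e^{-16x},\qquad t(x)=t_0+\frac{s_0-s(x)}{32},\qquad\rho(x)=\rho_0e^{-x/4}.$$
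*If $\rho(\ell)\le\varepsilon_2s(\ell)$, then*
$$N(s_0,t_0,\rho_0)\le e^{C\ell}\,N\big(s(\ell),t(\ell),\rho(\ell)\big).$$

*Proof.* Along the path we have $\rho\le\varepsilon_2s$ and $s\le(1-e^{-t})/30$. Also
$$\dot s=-16s,\qquad\dot t=s/2,\qquad\dot\rho=-\rho/4.$$
We apply (5) with
$$g=s(1-w)(1-2w),\qquad w(z)=\frac{\delta}{e^{2s}-z}.$$
Then $g(1)=0$ and $g'(1)=s/\delta\ge1/3$.

For $|z|\le e^s$ with argument $\vartheta\in[-\pi,\pi]$, we have $|e^{2s}-z|\ge\max(\delta/2,|\sin(\vartheta/2)|)$. Hence
$$|w|\le2,\qquad|g|\le15s,\qquad|g'(z)|\le\frac{Cs^2}{(s+|\vartheta|)^2}.$$
In particular $\int|\partial_\vartheta g|^2d\vartheta\le Cs$ on every circle $|z|=R\le e^s$. We apply (4) to the three vector fields in (5), for arbitrary unit vectors $u,v,a$ in $\operatorname{Dom}D$.

- On $|z|=e^s$, the function $16s-\operatorname{Re}g$ is at least $s$, so its $Q$ is at most $C$. Thus $\langle T(X_{\rm out})\rangle_u\le16s\langle D\rangle_u+C$.
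- On $|z|=e^{-t}$ we have $|w|\le1/10$, so $\operatorname{Re}g-s/2\ge s/6$. Again $Q\le C$. Thus $\langle T(X_{\rm in})\rangle_v\ge\frac s2\langle D\rangle_v-C$.
- The function $h(\zeta)=(1+s\zeta)g(1+s\zeta)/(s\zeta)$ is holomorphic and bounded by $30$ on $\overline{\mathbb D}$, with $h(0)\ge1/3$. We have $X_{\rm pt}(z)/z=h(\rho z/s)$. For a small absolute constant $\varepsilon_2$, its real part on the circle is at least $1/4$ and has uniformly bounded second derivative. Thus $\langle T(X_{\rm pt})\rangle_a\ge\frac14\langle D\rangle_a-C$.

Let $N_E(x)$ be the maximum of $\|m(a\otimes v)\|$ over unit $a,v\in F_E$, where $m=m_{s(x),t(x),\rho(x)}$. It is a Lipschitz function of $x$. Fix an interior point where it is differentiable, and a maximizing pair $a,v$ there. Put $\Psi=m(a\otimes v)$ and $u=\Psi/N_E$.

Each of $a$ and $v$ is a top singular vector when the other is held fixed. So for all $b\in F_E$,
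$$\langle\Psi,m(b\otimes v)\rangle=N_E^2\langle a,b\rangle,\qquad\langle\Psi,m(a\otimes b)\rangle=N_E^2\langle v,b\rangle.$$
Pairing (5) with $\Psi$ therefore gives
$$\langle T(X_{\rm out})\rangle_u=\langle T(X_{\rm pt})\rangle_a+\langle T(X_{\rm in})\rangle_v.$$
At the chosen point, the derivative of $N_E$ equals that of $\|m(a\otimes v)\|$ with $a,v$ fixed. Combining these facts,
$$\frac d{dx}\log N_E=16s\langle D\rangle_u-\frac s2\langle D\rangle_v-\frac14\langle D\rangle_a\ge-C.$$
The constant does not depend on $E$. Integrate and let $E\to\infty$. ∎

*Proof of Theorem A.* Put $\varepsilon=\min(\varepsilon_1,\varepsilon_2,1)$, and define $\ell$ by $e^{\ell/4}=6/\varepsilon$. Set
$$\sigma=\frac1{60t_*},\qquad\eta=6\sigma e^{-16\ell},\qquad\lambda=1+\frac{\sigma(1-e^{-16\ell})}{32}\in(1,2),$$
and let $k(t)=N(t,t,\eta t)$.

For $0<t\le t_*$ we have $\sigma t\le(1-e^{-t})/30$. The path of Lemma 5 starting at $(\sigma t,t,\eta t)$ ends at $(s,\lambda t,\varepsilon s)$, where $s=\eta t/6$. By Lemmas 5 and 4,
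$$k(t)\le N(\sigma t,t,\eta t)\le C\,N(s,\lambda t,\varepsilon s)\le C_1N(\lambda t,\lambda t,\eta t)^{1/2}\le C_1k(\lambda t)^{1/2}.$$
On $[t_*,2t_*]$ we have $k\le N(t_*,t_*,1/2)$, which is finite by (10). By induction over the intervals $[\lambda^{-j-1}t_*,\lambda^{-j}t_*]$,
$$k(t)\le\max\{C_1^2,\ N(t_*,t_*,1/2)\}\qquad(0<t\le t_*).\qquad∎$$

Taking $t=1/(1+E)$ gives, for $a$ of dimension $\Delta$,
$$\|P_EA(a)P_E\|\le C_a(1+E)^\Delta.\tag{11}$$
Each mode of $a$ is a graded component of $A(a)$. So (11) gives the polynomial energy bounds assumed in [CKLW] and [AMT].

## 5. Proof of Theorem B

Let $V$ be a simple unitary VOA. It is energy-bounded by (11). For $a$ of weight $d$ write $Y(a,z)=\sum a_nz^{-n-d}$. For $f\in C^\infty(S^1)$, let $Y(a,f)$ be the closure of $\sum\hat f_na_n$. Write $L(f)=Y(\nu,f)$, where $\nu$ is the conformal vector. Let $\mathcal H^\infty$ be the Fréchet space of smooth vectors for $L_0$.

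We use three standard facts about energy-bounded simple unitary VOAs.

- **(N1)** [CKLW, §6] The space $\mathcal H^\infty$ is a common core on which the smeared fields act continuously. On it, the adjoint of a smeared field is a sum of smeared fields with the same support, and fields with disjoint supports commute.
- **(N2)** [GW; TL; CKLW, Proposition 6.4; see also CTW, §2.3] For real $p$, the operator $L(p)$ is self-adjoint and $e^{ixL(p)}$ is a strongly continuous group on $\mathcal H^\infty$. There is a projective unitary representation $W$ of $\mathrm{Diff}_+(S^1)$ preserving $\mathcal H^\infty$ such that, for primary $a$,
$$W(\gamma)Y(a,f)W(\gamma)^*=Y\big(a,((\gamma')^{d-1}f)\circ\gamma^{-1}\big).$$
For $a=\nu$ this holds up to an additive scalar.
- **(N3)** [CKLW, Theorem 8.1] Let $\mathscr F$ be a generating set of quasi-primary vectors. Let $\mathcal A_{\mathscr F}(I)$ be the von Neumann algebra generated by their fields smeared in $I$. If $\mathcal A_{\mathscr F}(I)$ and $\mathcal A_{\mathscr F}(I')$ commute for a pair of complementary open intervals, then $V$ is strongly local.

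By unitarity, $V$ is a direct sum of irreducible Virasoro modules. So we may take $\mathscr F$ to consist of $\nu$ and the primary vectors of positive weight.

**Lemma 6 (local energy bound).** *Let $a\in\mathscr F$ have weight $d$. Let $0\le p\le1$ be smooth, with $p=1$ near $\operatorname{supp}f$. There are constants $b,C$, depending on $a,f,p$, such that $H=L(p)+b\ge1$ and*
$$\|Y(a,f)v\|\le C\|H^dv\|\qquad(v\in\mathcal H^\infty).$$

*Proof.* Let $0<\beta\le1$, and let $\Pi_k$ be the spectral projection of $\beta L_0$ for $[k,k+1)$. A smeared field is an integral of rotates of $A(a)$, so (11) gives
$$\|\Pi_lY(a,g)\Pi_k\|\le C\beta^{-d}(1+k+l)^d\|g\|_{L^1}.$$
Moreover $[\beta L_0,Y(a,g)]=iY(a,\beta g')$, and for any operator $X$,
$$\|\Pi_l[\beta L_0,X]\Pi_k\|\ge(|l-k|-1)\,\|\Pi_lX\Pi_k\|.$$
Put $|g|_\beta=\beta^{-d}\max_{0\le j\le d+2}\|\beta^jg^{(j)}\|_{L^1}$. Using the commutator $d+2$ times when $|l-k|\ge2$, we get
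$$\|\Pi_lY(a,g)\Pi_k\|\le C|g|_\beta\,(1+k)^d(1+|l-k|)^{-2}.$$
By the Schur test, with $C$ independent of $\beta$,
$$\|Y(a,g)v\|\le C|g|_\beta\,\|(1+\beta L_0)^dv\|.\tag{12}$$

For $0<\varepsilon<1$ put $p_\varepsilon=p+\varepsilon(1-p)>0$. Let $\beta\in(0,1]$ be its harmonic mean, and let $\gamma$ be a diffeomorphism with $\gamma'=\beta/p_\varepsilon$. By (N2),
$$W(\gamma)L(p_\varepsilon)W(\gamma)^*=\beta L_0-b_\varepsilon.$$
Here $-b_\varepsilon$ is the bottom of the spectrum of $L(p_\varepsilon)$, so the energy inequality gives $b_\varepsilon\le C\|p''\|_\infty$. Fix $b\ge1+\sup_\varepsilon b_\varepsilon$.

Near $\operatorname{supp}f$ we have $\gamma'=\beta$. So $f$ is transported to $g=\beta^{d-1}f\circ\gamma^{-1}$, and $|g|_\beta=\max_{j\le d+2}\|f^{(j)}\|_{L^1}$ does not depend on $\varepsilon$. Now (12) gives
$$\|(Y(a,f)-k_\varepsilon)v\|\le C\|(L(p_\varepsilon)+b)^dv\|,$$
where the scalar $k_\varepsilon$ vanishes unless $a=\nu$.

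Taking $v=\mathbf 1$ shows that $k_\varepsilon$ is bounded. It can then be absorbed into $C$, since $L(p_\varepsilon)+b\ge1$. The vector on the right is a polynomial in $\varepsilon$, so we may let $\varepsilon\to0$. ∎

*Proof of Theorem B.* Let $\mathcal M=\mathcal A_{\mathscr F}(I')$. Let $X=Y(a,f)$ with $a\in\mathscr F$ and $\operatorname{supp}f\subset I$. Choose $p$ in Lemma 6 with support in $I$. Take a real even $\chi\in C_c^\infty(\mathbb R)$ with integral $1$, and put
$$S_\varepsilon=\int\chi(x)e^{i\varepsilon xH}dx.$$
This operator is self-adjoint and preserves $\mathcal H^\infty$. For $v\in\mathcal H^\infty$ we have $S_\varepsilon v\to v$ in $\mathcal H^\infty$ as $\varepsilon\to0$. Also $H^dS_\varepsilon$ is bounded. By Lemma 6 and the closedness of $X$, the operator $B_\varepsilon=XS_\varepsilon$ is everywhere defined and bounded.

Let $X'$ be one of the smeared fields generating $\mathcal M$. On $\mathcal H^\infty$ it commutes with $X$, $X^*$ and $H$. Differentiating $e^{ixH}X'e^{-ixH}$ shows that it also commutes there with $e^{ixH}$.

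Thus $S_\varepsilon$, $B_\varepsilon$ and $B_\varepsilon^*$ preserve the core $\mathcal H^\infty$ of $X'$ and commute with $X'$ on it. (On this core $B_\varepsilon^*=S_\varepsilon X^*$.) Hence $S_\varepsilon,B_\varepsilon\in\mathcal M'$.

For $y\in\mathcal M$ and $v\in\mathcal H^\infty$ we now have
$$S_\varepsilon yv\to yv,\qquad XS_\varepsilon yv=yXS_\varepsilon v\to yXv.$$
Since $X$ is closed with core $\mathcal H^\infty$, this gives $yX\subset Xy$. So $X$ is affiliated with $\mathcal M'$, and $\mathcal A_{\mathscr F}(I)\subset\mathcal M'$. Apply (N3). ∎

## 6. Proof of Theorem C

We return to a unitary full VOA $F$. By Theorem A and (V2), the operator
$$Y(a,z):\mathcal H_R\to\mathcal H_{R'}\qquad(R<|z|<R')$$
is bounded. It is real analytic in $z$, because the bounded operator $z^{L_0}\bar z^{\bar L_0}$ is real analytic on $0<|z|<1$.

### 6.1 Changes of coordinate

A *germ* is a holomorphic germ $f$ at $0$ with $f'(0)\ne0$. Its *centre* is $f(0)$. Juxtaposition of maps denotes composition, and a number $q$ also denotes the map $z\mapsto qz$.

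On each $F_E$, the operators $T(X)$ with $X(0)=0$ integrate to a representation $U$ of the group of germs with centre $0$. It satisfies
$$U(\lambda)=\lambda^{L_0}\bar\lambda^{\bar L_0},\qquad U\big(z/(1+z)\big)=e^{-J}.$$
For any germ put $U(f)=U(f-f(0))$ and $Y(a;f)=Y(U(f)a,f(0))$. If $\partial_xf_x=X_x\circ f_x$, then (V2) gives
$$\partial_xY(a;f_x)=[T(X_x),Y(a;f_x)].\tag{13}$$
As in (5), vector fields holomorphic on $\mathbb D$ are handled by Taylor approximation.

Let $\psi$ be a disc or an automorphism of $\mathbb D$. Choose Riemann maps $g_x$ onto a nondecreasing family of domains, smooth in $(x,z)\in[0,1]\times\overline{\mathbb D}$, with $g_0=\psi$ and $g_1=\mathrm{id}$. For a disc, these come from a smooth foliation of the annulus between $\psi(S^1)$ and $S^1$. If $\psi(0)=0$, take $g_x(0)=0$.

The path $\psi_x=g_x^{-1}\psi$ runs from $\mathrm{id}$ to $\psi$. It satisfies $\partial_x\psi_x=X_x\circ\psi_x$, where $X_x=-\partial_xg_x/g_x'$ has $\operatorname{Re}(X_x/z)\le0$ on the circle. By (4) and Gronwall's inequality, every $C^1$ curve $\Psi_x$ in some $\mathcal H_R$ with $R<1$ satisfies
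$$\partial_x\Psi_x=T(X_x)\Psi_x\quad\Longrightarrow\quad\|\Psi_1\|\le C_\psi\|\Psi_0\|.\tag{14}$$

Suppose $\psi(0)=0$. By (13), we can apply (14) to finite sums
$$\Psi_x=\sum_jY(a_j;\psi_xf_j)U(\psi_x)v_j,\qquad0<|f_j(0)|<1.$$
So $\Psi_0\mapsto\Psi_1$ is well defined and bounded. On $F$ it equals $U(\psi)$, as one sees by taking $a_j=\mathbf 1$. Thus $U(\psi)$ is bounded, a fact due to Neretin and Henriques–Tener (see [HT1]), and
$$U(\psi)Y(a;f)v=Y(a;\psi f)U(\psi)v\qquad(a,v\in F,\ 0<|f(0)|<1).\tag{15}$$

### 6.2 Pairs of pants

**Lemma 7.** *Let $f,g$ be disjoint discs with $g(0)=0$. Then $Z(f,g):a\otimes v\mapsto Y(a;f)U(g)v$ is bounded from $\mathcal H\otimes\mathcal H$ to $\mathcal H$.*

*Proof.* Let $\gamma_r(z)=(z+r)/(1+rz)$ and $\delta=r^{-2}-1$. Then
$$Y(a;\gamma_r)=r^DA(\delta^De^{-J}r^Da)r^{-D}.$$
Fix $0<q<1$, and consider first $Z=Z(\gamma_rq,q)$ with $r$ near $1$. By (3),
$$\langle Z(a\otimes u),Z(b\otimes v)\rangle=\sum_O\delta^{\Delta_O}\langle A^-(O)(q/r)^Da,(qr)^Db\rangle\,\langle(qr)^Du,A(O)(q/r)^Dv\rangle.$$
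For $r\ge\sqrt q$, Theorem A gives $\|Z\|^2\le C\sum_O(C_q\delta)^{\Delta_O}$. Since $\dim F_E\le C^{E+1}$, this is finite when $r$ is close enough to $1$.

In general, choose $R>1$ such that $fR$ and $gR$ are still disjoint discs, and fix $q\in(1/R,1)$. Join their closed images by a smooth arc in $\mathbb D$, to form a compact set $K$ with connected complement. Let $\psi$ be a disc bounded by a level curve of the exterior Riemann map of $K$. Normalize it by $\psi(0)=0$ and $\psi(r)=f(0)$ with $0<r<1$.

As the level curve shrinks to $K$, we have $r\to1$. Otherwise Montel's theorem would give a nonconstant holomorphic map $\mathbb D\to K$ taking both values $g(0)$ and $f(0)$. Its image would be open and connected, which is impossible.

By the Schwarz lemma, $f_1=q^{-1}\gamma_r^{-1}\psi^{-1}f$ and $g_1=q^{-1}\psi^{-1}g$ are discs with centre $0$. By (15),
$$Z(f,g)=U(\psi)\,Z(\gamma_rq,q)\,\big(U(f_1)\otimes U(g_1)\big).$$
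For $r$ near $1$, every factor is bounded. ∎

**Proof of (1).** Take $f(z)=\varepsilon/(1+qz)$ and $g(z)=\varepsilon qz/(1+qz)$. These are disjoint discs for small $\varepsilon$. Equation (2) with $O=\mathbf 1$ says
$$\langle\mathbf 1,Z(f,g)(\theta a\otimes b)\rangle=\langle q^Da,q^Db\rangle.$$
This functional is bounded on $\mathcal H\otimes\mathcal H$, so $\sum_Oq^{4\Delta_O}<\infty$ for every $q<1$. ∎

For round discs, Lemma 7 and scaling show that
$$\xi\otimes\xi'\mapsto Y(\xi,z)\xi'\ \text{ is bounded }\ \mathcal H_{R_1}\otimes\mathcal H_{R_2}\to\mathcal H_R\quad\text{if }R_1+R_2<|z|<R-R_1,\tag{16}$$
locally uniformly in $z$.

### 6.3 Correlation functions

A product of vertex operators is *radially ordered* if the moduli of the points decrease from left to right.

**Lemma 8.** *The radially ordered product of $Y(a,z)$ and $Y(b,w)$, as an operator $\mathcal H_R\to\mathcal H_{R'}$, extends continuously to all $z\ne w$ in the annulus $R<|\cdot|<R'$.*

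*Proof.* Scale so that $R'=1$. Given $z_0\neq w_0$, choose a disc $\psi$ with centre $0$ such that $\psi(\mathbb D)\supset R\overline{\mathbb D}\cup\{w_0\}$ and $z_0\notin\psi(\overline{\mathbb D})$. On the connected set
$$\big(\mathbb D\setminus\psi(\overline{\mathbb D})\big)\times\big(\psi(\mathbb D)\setminus R\overline{\mathbb D}\big)$$
define
$$G(z,w)=\big[Y(a,z)U(\psi)\big]\,\big[Y(b;\psi^{-1}(w+\cdot))\,U(\psi^{-1}R)\big].$$

Both brackets are bounded on $\mathcal H$ by Lemma 7. They are also real analytic. Indeed, $Y(a,z+\zeta)=Y(\tau_\zeta a,z)$ for small $\zeta$, and $\tau_\zeta a$ is a power series in $\zeta,\bar\zeta$ that converges in any given $\mathcal H_\rho$ near $\zeta=0$.

For $|z|>\max_{\overline{\mathbb D}}|\psi|$, (15) gives $G(z,w)=Y(a,z)Y(b,w)R^D$. By analytic continuation, the matrix elements of $G$ between vectors of $F$ are the four-point functions of (V4). So $G(z,w)R^{-D}$ equals the radially ordered product whenever $|z|\ne|w|$. ∎

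Call $x\in\mathbb C$ *admissible* for $(z_1,\dots,z_n)$ if the numbers $|z_i-x|$ are distinct and nonzero. For admissible $x$ put
$$\Phi^x=\tau_x\prod_iY(a_i,z_i-x)\,\mathbf 1\in\overline F,$$
with the product radially ordered. By (V2), $\Phi^x$ is locally constant in $x$.

For generic $(z_i)$, the perpendicular bisectors of the pairs of points are distinct. Any two admissible points can then be joined by a path that avoids the $z_i$ and crosses one bisector at a time. By Lemma 8, $\Phi^x$ does not jump at a crossing. So $\Phi^x$ is independent of $x$, and by continuity this holds for all configurations.

Call the common value $\Phi(a_1,z_1;\dots;a_n,z_n)$, or $\Phi(\mathbf a,\mathbf z)$. It is single-valued and symmetric by construction.

It is real analytic with values in $\mathcal H_R$ wherever $\max|z_i|<R$. To see this, choose an admissible $x$ close to $0$. By (1), $\|\tau_x^*P_E\|\le e^{C|x|(E+1)}$. Hence $\tau_x:\mathcal H_{R'}\to\mathcal H_R$ is bounded for $R'<R$ and small $x$.

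The construction also gives
$$\tau_x\Phi(\mathbf a,\mathbf z)=\Phi(\mathbf a,\mathbf z+x),\qquad Y(b,w)\Phi(\mathbf a,\mathbf z)=\Phi(b,w;\mathbf a,\mathbf z)\quad(|w|>\max|z_i|).$$
The Ward identities (V2) for $L_n,\bar L_n$ with $n\ge-1$ hold for $\Phi$ on the dense set of radially ordered configurations, hence everywhere.

We claim that
$$Y\big(\Phi(\mathbf a,\mathbf z),x\big)\,\Phi(\mathbf b,\mathbf w)=\Phi(\mathbf a,\mathbf z+x;\ \mathbf b,\mathbf w)\quad\text{if }\max|z_i|+\max|w_j|<|x|.\tag{17}$$
Use induction on the number of points $z_i$. The case of no points is trivial. By (16) and analyticity, we may assume that $z_1$ is near $x/2$ and that all other $z_i,w_j$ have modulus below $|x|/10$. The induction step is then the identity
$$Y\big(Y(a_1,z_1)\xi,x\big)\xi'=Y(a_1,x+z_1)Y(\xi,x)\xi'.$$
For $\xi,\xi'\in F$ this is (V4). By (16) it extends to $\xi,\xi'\in\mathcal H_{|x|/10}$.

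**Proof of (2).** For a vertex $v$ of $\mathsf T$, let $z^v$ be the position of its rightmost leaf. If $v$ has left and right children $v',v''$, put
$$x_v=z^{v'}-z^{v''},\qquad Y_v=Y(Y_{v'},x_v)Y_{v''},\qquad R_v=|x_v|+R_{v'}.$$
At the leaf $i$ put $Y_i=a_i$ and $R_i=0$. The iterated OPE is the series $\langle u,\tau_{z^{\rm root}}Y_{\rm root}\rangle$, for $u\in F$. Consider the domain
$$R_{v'}+R_{v''}<|x_v|\quad\text{for all inner vertices }v.\tag{18}$$

This domain contains $U^c_{\mathsf T}$. By definition, $U^c_{\mathsf T}$ is the union of those punctured polydiscs in the ratios $x_{\rm child}/x_{\rm parent}$ on which no two points collide. Suppose (18) fails at $v$. Shrink the ratios directly below $v$ until equality holds. Choose phases so that the $x_w$ in the left subtree point opposite to $x_v$ and those in the right subtree point along $x_v$. We remain in the same polydisc, but the leftmost leaves of the two subtrees now collide.

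On (18), enlarge the radii $R_v$ slightly, working up from the leaves. Then (16) applies at every vertex, with room to insert a factor $q^D$, $q<1$, on every inner edge. Expand each inner edge $e$ in the basis $O$. The terms are locally uniformly bounded by $C\prod_eq^{\Delta_{O_e}}$, which is summable by part (1). By (17) and induction over the tree, the sum is $\langle u,\Phi\rangle$. ∎

**Proof of (3).** Choose $|\omega|=1$ with $|\operatorname{Re}\bar\omega(z_i-z_j)|\ge d/n^2$ for all $i\ne j$. This is possible because each pair excludes a set of angles of measure at most $2\pi/n^2$.

Take $x=-\lambda\omega$ with $\lambda$ large. The numbers $\log|z_i-x|$ are then separated by at least $2t$, where $t=d/(3n^2\lambda)$. Theorem A and scaling give
$$|\langle\mathbf 1,\Phi^x\rangle|\le\prod_iC\,(\eta t|z_i-x|)^{-\Delta_i}\|a_i\|.$$
Let $\lambda\to\infty$. ∎

### 6.4 Sewing

**Proof of (4).** The formula in Theorem C defines $Z(f_1,\dots,f_n)$ on $F^{\otimes n}$ for any germs with distinct centres in $\mathbb D$. It agrees with the definition in Lemma 7.

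Let $\psi$ be a disc or an automorphism. By the Ward identities, (14) applies to finite sums of vectors $Z(\psi_xf_1,\dots,\psi_xf_n)\xi$, with $n$ and the germs varying from term to term. As in the proof of (15), it follows that $Z(\psi)$ is bounded and
$$Z(\psi)Z(f_1,\dots,f_n)=Z(\psi f_1,\dots,\psi f_n).\tag{19}$$
Moving one centre to $0$ by an automorphism, we see that $Z(f,g)$ is bounded for all disjoint discs $f,g$.

Next we show that, for such $f,g$ and two families of germs with distinct centres in $\mathbb D$,
$$Z(f,g)\big(Z(f_1,\dots,f_k)\otimes Z(g_1,\dots,g_l)\big)=Z(ff_1,\dots,ff_k,gg_1,\dots,gg_l).\tag{20}$$
By (19) we may assume $g(0)=0$. It suffices to treat the case where the $f_i,g_j$ are translations. Both sides are real analytic in their centres, so we may assume these have modulus below any given $\varepsilon>0$.

Take small disjoint round discs $f_0(z)=f(0)+\rho z$ and $g_0(z)=\rho z$. For small $\varepsilon$, the maps $f_0^{-1}f\varepsilon$ and $g_0^{-1}g\varepsilon$ are discs with centre $0$. So
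$$Z(f,g)(\varepsilon^D\otimes\varepsilon^D)=Z(f_0,g_0)\big(Z(f_0^{-1}f\varepsilon)\otimes Z(g_0^{-1}g\varepsilon)\big)$$
holds on $F\otimes F$ by definition, and hence on $\mathcal H\otimes\mathcal H$. With (19), this reduces (20) to the pair $(f_0,g_0)$, where it is (17).

Finally, let $f_1,\dots,f_n$ be disjoint discs, $n\ge2$. Join the images of $f_2,\dots,f_n$ by arcs avoiding the image of $f_1$, and take a thin neighbourhood. This gives a disc $g$, disjoint from $f_1$, whose open image contains the closed images of the others. By (20),
$$Z(f_1,\dots,f_n)=Z(f_1,g)\big(1\otimes Z(g^{-1}f_2,\dots,g^{-1}f_n)\big).$$
This operator is bounded, by induction on $n$. The same formula and (20) give
$$Z(f_1,\dots,f_n)\big(Z(h_1,\dots,h_k)\otimes1\big)=Z(f_1h_1,\dots,f_1h_k,f_2,\dots,f_n).$$
Symmetry gives composition in the other slots, and the case $n=1$ is (19).

For $q<1$ close to $1$ we have $Z(f_1,\dots,f_n)=q^DZ(q^{-1}f_1,\dots,q^{-1}f_n)$. This is trace class by part (1). ∎

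## References

- [Ad] A. Adve, *A converse theorem for hyperbolic surface spectra and the conformal bootstrap*, preprint (2025).
- [AMT] M. S. Adamo, Y. Moriwaki, Y. Tanimoto, *Osterwalder–Schrader axioms for unitary full vertex operator algebras*, arXiv:2407.18222.
- [CKLW] S. Carpi, Y. Kawahigashi, R. Longo, M. Weiner, *From vertex operator algebras to conformal nets and back*, Mem. Amer. Math. Soc. 254 (2018); arXiv:1503.01260.
- [CTW] S. Carpi, Y. Tanimoto, M. Weiner, *Local energy bounds and strong locality in chiral CFT*, Comm. Math. Phys. 390 (2022); arXiv:2103.16475.
- [FH] C. J. Fewster, S. Hollands, *Quantum energy inequalities in two-dimensional conformal field theory*, Rev. Math. Phys. 17 (2005).
- [GW] R. Goodman, N. R. Wallach, *Projective unitary positive-energy representations of Diff(S¹)*, J. Funct. Anal. 63 (1985).
- [HK] Y.-Z. Huang, L. Kong, *Full field algebras*, Comm. Math. Phys. 272 (2007).
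- [HT1] A. G. Henriques, J. E. Tener, *Integrating positive energy representations of the Virasoro algebra*, arXiv:2506.08684.
- [HT2] A. G. Henriques, J. E. Tener, *Every conformal net has an associated unitary VOA*, arXiv:2507.20735.
- [HT3] A. G. Henriques, J. E. Tener, *A genus zero functorial CFT associated to the vacuum sector of a conformal net*, arXiv:2608.24437.
- [HT4] A. G. Henriques, J. E. Tener, *Integrable VOAs*, arXiv:2612.14770.
- [M1] Y. Moriwaki, *Two-dimensional conformal field theory, full vertex algebra and current-current deformation*, Adv. Math. 427 (2023).
- [M2] Y. Moriwaki, *Convergence and operadic compatibility of bulk and boundary OPEs in two-dimensional conformal field theory*, arXiv:2410.02648.
- [MSZ] J. Maldacena, D. Simmons-Duffin, A. Zhiboedov, *Looking for a bulk point*, JHEP 01 (2017) 013.
- [OA] OpenAI, *Strongly rational unitary vertex operator algebras and conformal nets*, preprint (September 2026), github.com/openai/math.
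- [TL] V. Toledano Laredo, *Integrating unitary representations of infinite-dimensional Lie groups*, J. Funct. Anal. 161 (1999).
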